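\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathcal{F}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\Rot}{\mathfrak{F}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\VVec}{\mathrm{Vec}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\FPdim}{\mathrm{FPdim}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Simple unitary fusion categories of multiplicity one]{Classification of simple unitary fusion categories of multiplicity one, up to finitely many exceptions}
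\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, with at most finitely many exceptions, a simple unitary fusion category of multiplicity one has the fusion rules of a cyclic group of prime order or of $\PSU(2)_k$ with $k$ odd. There is no bound on the rank, and no braiding or commutativity is assumed. For unitary categories of all sufficiently large ranks, this answers a question of Liu, Palcoux and Ren. The main step derives a spectral gap for the fusion graph of a smallest object from the Schur product criterion. As an application, every unitary braided fusion category of multiplicity one without non-trivial invertible objects is a product of categories of type $\PSU(2)_k$, with $k$ odd, and members of a fixed finite list.
\end{abstract}

\maketitle

\section{Introduction}

A fusion ring has \emph{multiplicity one} if all its fusion coefficients are $0$ or $1$. It is \emph{simple} if it is non-trivial and has no proper non-trivial fusion subring. The same words apply to a fusion category through its Grothendieck ring \cite{EGNO}. A \emph{unitary Grothendieck ring} is the Grothendieck ring of a unitary fusion category. Two infinite families of simple unitary fusion categories of multiplicity one are known: the pointed categories with the fusion rules of $\VVec(C_p)$, for $p$ prime, and the integer spin parts $\PSU(2)_k$ of $\SU(2)_k$, for odd $k\ge3$.

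Liu, Palcoux and Ren determined the complex Grothendieck rings of multiplicity one and rank at most six. They found no simple one outside these two families, and asked whether one exists in any rank \cite[\S5.6]{LPR}. Enumeration cannot answer this negatively, since neither the rank nor the dimension of a generator is bounded in advance. We establish in \S\ref{sec:crit} criteria which are valid in every rank, and apply them in \S\ref{sec:simple}. They give the following theorem, proved in \S\ref{sub:proof}.

\begin{theorem}\label{thm:main}
There is an effectively computable absolute constant $D_0$ such that every simple unitary Grothendieck ring $\F$ of multiplicity one with $\FPdim(\F)>D_0$ is the Grothendieck ring of one of the following:
\begin{itemize}
\item $\VVec(C_p)$, with $p$ prime,
\item $\PSU(2)_{2r-1}$, with $r\ge2$.
\end{itemize}
In particular, only finitely many simple unitary fusion categories of multiplicity one have fusion rules outside these two families.
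\end{theorem}

The rank is at most $\FPdim(\F)$, so the theorem covers every rank above $D_0$. It falls short of the full question in two respects: it assumes unitarity, and it does not show that the finite set of exceptions is empty. We know of no exception, and by \cite{LPR} there is none of rank at most six. The statement fails for multiplicity two, and it fails for abstract fusion rings; see \S\ref{sub:small} and \S\ref{sub:rings}.

The proof studies a non-trivial simple object $x$ of smallest dimension $\delta$, and the number $n$ of summands of $x^*\otimes x$. When there is no non-trivial invertible object, multiplicity one forces $n-1<\delta<n$. The cases are then as follows:
$$\begin{array}{c|c|c|c}
n & \text{conclusion} & \text{tool} & \text{subsection}\\ \hline
2 & \PSU(2)_{2r-1} & \text{counting} & \ref{sub:two}\\ \hline
3 & \FPdim \text{ is bounded} & \text{spectral gap and counting} & \ref{sub:three}\\ \hline
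\ge4 & \FPdim \text{ is bounded in terms of } n & \text{spectral gap} & \ref{sub:four}\\ \hline
\text{large} & \text{impossible} & \text{spectral gap and Schur product} & \ref{sub:many}
\end{array}$$

Earlier classifications in multiplicity one are by computer and in bounded rank. Besides \cite{LPR}, Vercleyen and Slingerland listed the fusion rings up to rank nine \cite{VS}, and Vercleyen the categories up to rank seven \cite{Ver}. For finite groups, Kazarin and Chankov proved that simply reducible groups are solvable \cite{KC}. Our main input is the Schur product criterion of Liu, Palcoux and Wu \cite{LPW}, in the stronger form due to Huang, Liu, Palcoux and Wu \cite{HLPW}. The idea of obtaining a spectral gap from local data comes from \.Zuk's criterion \cite{Zuk}, which Vaes and Valvekens adapted to tensor categories \cite{VV}. Consequences and open problems are collected in \S\ref{sec:obs}.

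\section{Criteria in multiplicity one}\label{sec:crit}

The first and last criteria of this section are combinatorial. The three others require a unitary categorification.

\subsection{Notations}

Let $\F$ be a fusion ring of multiplicity one, with basis $B$ and rank $r$. Write $d_y=d(y)=\FPdim(y)$, and put
$$D=\sum_{y\in B}d_y^2=\FPdim(\F),\qquad \Sigma=\sum_{y\in B}d_y,\qquad M=\max_{y\in B}d_y,\qquad \dd=\sum_{y\in B}d_y\,y,\qquad \jj=\sum_{y\in B}y.$$
We identify a subset of $B$ with the sum of its elements. Thus for $y,z\in B$ the product $yz$ is a subset of $B$, of cardinality $|yz|$. Since $d_y^2=d(yy^*)\le\Sigma$, we have
\begin{equation}\label{eq:M}
M^2\le\Sigma,\qquad D\le M\Sigma\le\Sigma^{3/2}.
\end{equation}

Give $\F_{\mathbb C}=\F\otimes\mathbb C$ the inner product, linear in the first variable, for which $B$ is orthonormal. Frobenius reciprocity reads $\ip{ab}{c}=\ip{b}{a^*c}=\ip{a}{cb^*}$. Elements of $\F_{\mathbb C}$ act on $\F_{\mathbb C}$ by left multiplication, and their eigenvalues and traces refer to this action. An element $y\in B$ has operator norm $d_y$, and $y\dd=d_y\dd$. For a unit vector $u\in\F_{\mathbb C}$ and $c\in B$, put
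$$\varphi_u(c)=\frac{\operatorname{Re}\ip{cu}{u}}{d_c}\in[-1,1].$$

We call $\F$ \emph{perfect} if $r\ge2$ and $1$ is the only invertible element of $B$. In that case we fix $x\in B\setminus\{1\}$ of smallest dimension, and put
$$\delta=d_x,\qquad X=x^*x,\qquad S=X\setminus\{1\},\qquad n=|X|,\qquad m=n-1.$$

\subsection{Counting criterion}

\begin{lemma}\label{lem:count}
Let $y,z\in B$ and $n_y=|y^*y|$. Then:
\begin{enumerate}
\item $|yz|=\ip{y^*y}{zz^*}$. In particular $n_{y^*}=n_y$ and $|yz|\le n_y$.
\item $\sum_{w\in B}d_w|yw|=d_y\Sigma$. In particular $d_y<n_y$ if $y$ is not invertible.
\item $\sum_{c\in y^*y}|cz|\le n_y|yz|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By multiplicity one, $|yz|=\ip{yz}{yz}=\ip{y^*y}{zz^*}$, which gives (1). The identity in (2) is $\ip{y\dd}{\jj}=d_y\ip{\dd}{\jj}$. It expresses $d_y$ as a weighted mean of the numbers $|yw|\le n_y$, and the one with $w=1$ equals $1$. For (3), count the summands of $y^*yz$ with multiplicity in two ways: $\sum_{c\in y^*y}|cz|=\sum_{w\in yz}|y^*w|\le n_y|yz|$.
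\end{proof}

\begin{theorem}\label{thm:squeeze}
If $\F$ is perfect, then $\delta^2\ge1+m\delta$ and $n-1<\delta<n$.
\end{theorem}

\begin{proof}
We have $\delta^2=d(X)\ge1+m\delta$, so $\delta>m$. The upper bound is Lemma \ref{lem:count}(2).
\end{proof}

\subsection{Schur product criterion}

Define a sesquilinear form on $\F_{\mathbb C}^{\otimes3}$ by
$$[a_1\otimes a_2\otimes a_3,\ b_1\otimes b_2\otimes b_3]=\sum_{w\in B}\frac{\ip{wa_1}{b_1}\ip{wa_2}{b_2}\ip{wa_3}{b_3}}{d_w}.$$
The following is the primary $3$-criterion of \cite[inequality (1.1)]{HLPW}. It holds in any multiplicity, and in the commutative case it is \cite[Corollary 8.5]{LPW}.

\begin{theorem}[\cite{HLPW}]\label{thm:schur}
If $\F$ is a unitary Grothendieck ring, then $[\,\cdot\,,\cdot\,]$ is positive semidefinite.
\end{theorem}

\begin{lemma}\label{lem:test}
Let $\F$ be a unitary Grothendieck ring. Let $u\in\F_{\mathbb C}$ be a unit vector, let $(v_y)_{y\in B}$ be vectors of $\F_{\mathbb C}$, and let $q=\sum_cq_cc$ with $q_c=q_{c^*}\in\mathbb R$. Then
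$$2\,\Big|\sum_y\frac{\ip{q}{y^*y}\ip{yu}{v_y}}{d_y}\Big|^2\le\Big(\sum_cq_c^2\,(1+\varphi_u(c))\Big)\sum_{w,y,z}\frac{\ip{wy}{z}\ip{wv_y}{v_z}}{d_w}.$$
\end{lemma}

\begin{proof}
Put $\xi=\sum_yy\otimes y\otimes v_y$, $\eta_1=q\otimes1\otimes u$ and $\eta_2=1\otimes q\otimes u$. Since $\ip{wy}{z}^2=\ip{wy}{z}$, the last sum in the statement is $[\xi,\xi]$. From the definition,
$$[\eta_i,\xi]=\sum_y\frac{\ip{q}{y^*y}\ip{yu}{v_y}}{d_y},\qquad[\eta_i,\eta_i]=\sum_cq_c^2,\qquad[\eta_1,\eta_2]=\sum_cq_c^2\,\frac{\ip{cu}{u}}{d_c}.$$
Apply the Cauchy--Schwarz inequality to $\eta_1+\eta_2$ and $\xi$.
\end{proof}

\subsection{Variance criterion}

The positivity in the next proof is known: in the language of Popa and Vaes \cite{PV}, the regular representation is admissible. We include the argument for completeness.

\begin{lemma}\label{lem:var}
Let $\F$ be a perfect unitary Grothendieck ring, let $u\in\F_{\mathbb C}$ be a unit vector, and let $\lambda=\|xu\|^2/\delta^2$. Then
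$$\sum_{c\in X}d_c(\varphi_u(c)-\lambda)=0,\qquad\sum_{c\in X}d_c(\varphi_u(c)-\lambda)^2\le\delta(1-\lambda)^2.$$
\end{lemma}

\begin{proof}
The equality says that $\ip{Xu}{u}=\lambda\delta^2$. For the inequality, we work in a unitary categorification, with its canonical spherical trace $\Tr$. Write $P_c$ for the projection onto the summand $c$ of $x^*\otimes x$ or of $x\otimes x^*$, so that $\Tr(P_c)=d_c$. The clockwise rotation by one strand
$$\Rot:\End(x^*\otimes x)\to\End(x\otimes x^*)$$
is unitary for the inner product $\Tr(b^*a)$. It satisfies $\Rot(\mathrm{id})=\delta P_1$ and $\Rot(\delta P_1)=\mathrm{id}$. Write $u=\sum_yu_yy$, and put
$$a=\sum_{c\in X}\frac{\ip{cu}{u}}{d_c}P_c=\sum_{y,z}u_y\overline{u_z}\,a_{y,z},\qquad a_{y,z}=\sum_{c\in X}\frac{\ip{cy}{z}}{d_c}P_c.$$

We first show that $\Rot(a)\ge0$. For $t\in xy$ choose an isometry $\iota_{t,y}:t\to x\otimes y$. Fix $y,z$. For $t\in xy\cap xz$, let $\kappa_t:z\to x^*\otimes x\otimes y$ be obtained from $\iota_{t,y}\iota_{t,z}^*$ by bending its incoming strand $x$. The $\kappa_t$ form an orthogonal basis of $\hom(z,x^*\otimes x\otimes y)$, and $\kappa_t^*\kappa_t=(d_t/d_z)\mathrm{id}_z$. Thus $\sum_t(d_z/d_t)\kappa_t\kappa_t^*$ is the projection onto the $z$-isotypic part. The partial trace $\Tr_y$ of this projection over the strand $y$ is $d_za_{y,z}$, so
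$$a_{y,z}=\sum_td_t^{-1}\Tr_y(\kappa_t\kappa_t^*).$$
The diagram $\Tr_y(\kappa_t\kappa_t^*)$ is a square with sides $y,t,z,t$. Its two legs $x$ are attached at the ends of $y$, and its two legs $x^*$ at the ends of $z$. Rotating it, and cutting it across the two sides $t$, gives $\Rot(\Tr_y(\kappa_t\kappa_t^*))=V_{t,z}^*V_{t,y}$, where
$$V_{t,y}=(\iota_{t,y}\otimes\overline{\iota_{t,y}})^*\,(\mathrm{id}_x\otimes\mathrm{coev}_y\otimes\mathrm{id}_{x^*}):x\otimes x^*\to t\otimes t^*$$
and $\overline{\iota_{t,y}}:t^*\to y^*\otimes x^*$ is the conjugate isometry. Hence $\Rot(a)=\sum_td_t^{-1}V_t^*V_t\ge0$, with $V_t=\sum_{y\in x^*t}u_yV_{t,y}$.

Now write $\Rot(a)=\sum_{e\in xx^*}b_eP_e$, with $b_e\ge0$. Unitarity of $\Rot$ gives $b_1=\Tr(a)/\delta=\lambda\delta$ and $\sum_ed_eb_e=\delta\,\Tr(aP_1)=\delta$. Applied to $a-\lambda\,\mathrm{id}$, it also gives
$$\sum_{c\in X}d_c\Big|\frac{\ip{cu}{u}}{d_c}-\lambda\Big|^2=\sum_{e\ne1}d_eb_e^2\le\frac1\delta\Big(\sum_{e\ne1}d_eb_e\Big)^2=\delta(1-\lambda)^2,$$
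where we used $d_e\ge\delta$ for $e\ne1$. Passing to real parts only decreases the left side.
\end{proof}

We use this lemma to compare the unweighted mean of $\varphi_u$ on $X$ with its weighted mean $\lambda$. Put
$$\Delta(x)=\sum_{c\in S}\frac1{d_c}-\frac{m^2}{\delta^2-1},\qquad T(x)=1-\frac{m}{\delta^2-1}+\sqrt{(\delta-1)\Delta(x)}.$$

\begin{corollary}\label{cor:mean}
In the setting of Lemma \ref{lem:var}, if $\lambda<1$ then $\sum_{c\in X}\varphi_u(c)\le n\lambda+(1-\lambda)T(x)$.
\end{corollary}

\begin{proof}
Write $\varphi_u(c)=\lambda+(1-\lambda)\ell_c$. Then $\ell_1=1$, $\sum_Sd_c\ell_c=-1$ and $\sum_Sd_c\ell_c^2\le\delta-1$. Let $\nu=m/(\delta^2-1)$. Since $d(S)=\delta^2-1$, we have $\sum_Sd_c(d_c^{-1}-\nu)^2=\Delta(x)$. By Cauchy--Schwarz,
\[\sum_{c\in X}\ell_c=1-\nu+\sum_{c\in S}d_c\ell_c(d_c^{-1}-\nu)\le T(x).\qedhere\]
\end{proof}

\subsection{Spectral gap criterion}

The element $x^*$ is also of smallest dimension, with the same $n$. So $T(x^*)$ is defined in the same way from $xx^*$.

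\begin{theorem}\label{thm:gap}
Let $\F$ be a perfect unitary Grothendieck ring. Suppose that $T(x),T(x^*)\le T$, where $0<T<n-1$. If $\lambda\delta^2$ is an eigenvalue of $X$ with $\lambda<1$, then
$$\lambda\le\Lambda(n,T):=\frac{T(n-2+T)}{(n-T)(n-1-T)}.$$
\end{theorem}

\begin{proof}
We may assume $\lambda>0$. Let $u$ be a corresponding unit eigenvector, and put $v=xu/\|xu\|$. Then $\|x^*v\|^2=\lambda\delta^2$. Put
$$A=n\lambda+(1-\lambda)T,\qquad s=1-\frac{(1-\lambda)(n-T)}{2m}>0.$$
Corollary \ref{cor:mean}, applied to $(x^*,v)$ and to $(x,u)$, gives
$$\sum_{w\in xx^*}\varphi_v(w)\le A,\qquad\sum_{c\in S}(1+\varphi_u(c))\le n-2+A=2ms.$$
Apply Lemma \ref{lem:test} with $q=s\cdot1+S$, with $v_x=v$, and with $v_y=0$ for $y\ne x$. We obtain
$$2\lambda(s+m)^2\le(2s^2+2ms)A,$$
that is, $\lambda(s+m)\le sA$. This rearranges to $\lambda m(1-s)\le(1-\lambda)Ts$. Substituting the value of $s$ and dividing by $1-\lambda$ gives
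$$\lambda m(n-T)\le T\big(2m-(1-\lambda)(n-T)\big).$$
This is $\lambda(n-T)(m-T)\le T(n-2+T)$.
\end{proof}

\subsection{Alon--Boppana criterion}

Let $\F$ be perfect. Let $\Gamma$ be the bipartite graph on a left and a right copy of $B$, in which the left vertex $y$ is joined to the right vertex $z$ when $z\in xy$. Its degrees are $|xy|$ on the left and $|x^*z|$ on the right, so they are at most $n$.

The next result is a variant of the Alon--Boppana bound \cite{Nil} for this irregular graph. The use of Chebyshev polynomials is classical, see for instance \cite{LPS}.

\begin{theorem}\label{thm:AB}
Let $\F$ be perfect, with $n\ge3$. Suppose that the eigenvalues of $X$ on $\dd^\perp$ are at most $\Lambda\delta^2$, where
$$0<\Lambda<\frac{4(n-1)}{n^2}.$$
Then $D$ is at most a computable constant depending only on $n$ and $\Lambda$.
\end{theorem}

\begin{proof}
Let $Q_k$ be the polynomial of degree $k$ with $Q_k(\cos^2\theta)=\cos2k\theta$, and put $\Pi=Q_k(X/(\Lambda\delta^2))$. Then $\Pi$ has norm at most $1$ on $\dd^\perp$, and $\Pi\dd=\gamma\dd$ with $\gamma=Q_k(1/\Lambda)$. Define $\omega>1$ by $\omega+\omega^{-1}=2/\sqrt\Lambda$. Then $\gamma\ge\omega^{2k}/2$, and the hypothesis on $\Lambda$ says that $\omega^2>n-1$. So we can fix $k=k(n,\Lambda)$ such that
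$$\gamma\ge2\sqrt\beta,\qquad\text{where }\beta=3(n-1)^{2k}.$$

For $y\in B$, the vector $\Pi y$ is supported in the ball of radius $2k$ around $y$ in $\Gamma$. This ball has at most $1+n\sum_{i=0}^{2k-1}(n-1)^i\le\beta$ vertices. Moreover $\|\Pi y\|\le1+\gamma d_y/\sqrt D$. Therefore
$$\gamma\Sigma=\ip{\Pi\dd}{\jj}=\sum_yd_y\ip{\Pi y}{\jj}\le\sqrt\beta\sum_yd_y\|\Pi y\|\le\sqrt\beta\,(\Sigma+\gamma\sqrt D).$$
It follows that $\Sigma^2\le4\beta D$. By \eqref{eq:M}, we get $\Sigma\le16\beta^2$ and $D\le64\beta^3$.
\end{proof}

\section{The simple unitary Grothendieck rings of multiplicity one}\label{sec:simple}

We go through the possible values of $n$ in increasing order.

\subsection{Notations}

In \S\S\ref{sub:two}--\ref{sub:many}, $\F$ is a simple perfect unitary Grothendieck ring of multiplicity one. By simplicity, every element of $B$ occurs in some power of $X$. So $\Gamma$ is connected, and by the Perron--Frobenius theorem the eigenvalue $\delta^2$ of $X$ is simple. Hence Theorem \ref{thm:gap} bounds all the eigenvalues of $X$ on $\dd^\perp$. The same holds for $xx^*$.

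\subsection{Two summands}\label{sub:two}

This is the familiar case of a graph of norm less than $2$.

\begin{proposition}\label{prop:two}
If $n=2$, then $\F$ is the Grothendieck ring of $\PSU(2)_{2r-1}$.
\end{proposition}

\begin{proof}
The connected graph $\Gamma$ has degrees at most $2$, and both copies of $1$ have degree $1$. So it is a path joining these two copies. Let $y_0=1,y_1,\dots,y_{r-1}$ be its left vertices, in order. Then $X=1+y_1$, and counting walks of length two gives
$$y_1y_i=y_{i-1}+y_i+y_{i+1}\qquad(1\le i\le r-1),$$
with $y_r=0$. This is the fusion rule for the spin $1$ object of $\PSU(2)_{2r-1}$. It determines the fusion ring, because it expresses each $y_i$ as a polynomial in $y_1$.
\end{proof}

\subsection{Three summands}\label{sub:three}

Here the fusion rules may begin like those of $\mathrm{SO}(3)$, where $3\cdot3=1+3+5$, and then there is no spectral gap. We first exclude this behaviour by counting.

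\begin{lemma}\label{lem:so3}
If $n=3$, then every element of $x^*x$ and of $xx^*$ has dimension at most $4$.
\end{lemma}

\begin{proof}
Suppose not. After replacing $x$ by $x^*$ if necessary, $X=1+c+c'$ with $d_{c'}>4$. As $\delta<3$, we have $d_c<4$, so $c$ and $c'$ are self-dual. Also
\begin{equation}\label{eq:heavy}
\delta^2-\delta-1\ge d_{c'}>4,
\end{equation}
so $\delta>2.7$. By Lemma \ref{lem:count}(3), for all $z\in B$,
\begin{equation}\label{eq:three}
1+|cz|+|c'z|\le3|xz|\le9.
\end{equation}

Let $b\in B$ have dimension $M$. Then $|yb|\ge d_y$ for all $y\in B$. So $|c'b|\ge5$, and \eqref{eq:three} gives $d_c\le|cb|\le3$. Hence $2<d_c<n_c\le1+(d_c^2-1)/\delta<4$, and $n_c=3$.

We claim that $c\in c^2$. Since $n_{c'}>d_{c'}>4$, inequality \eqref{eq:three} with $z=c'$ gives $|xc'|=3$. By Lemma \ref{lem:count}(1) this implies $c\in c'^2$, that is, $c'\in c'c$. Suppose that $c\notin c^2$. The product $xc$ contains $x$ and is not equal to $x$, so $|xc|=\ip{X}{c^2}\ge2$. Hence $|xc|=2$ and $c'\in c^2$, that is, $c\in c'c$. Now \eqref{eq:three} with $z=c$ gives $|c'c|\le2$, so $c'c=c+c'$. This is impossible because $d_c,d_{c'}>2$. The claim follows.

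Put $y_0=1$ and $y_1=c$, and write $y_1^2=1+y_1+y_2$. Then $y_2$ is self-dual, and $d(y_2)=d_c^2-d_c-1>4$ by \eqref{eq:heavy}. Consider the fusion graph of $y_1$, which is connected by simplicity. A vertex $z$ has degree $|y_1z|=\ip{1+y_1+y_2}{zz^*}$, and it has a loop exactly when $y_1\in zz^*$. So it has at most two neighbours other than itself. The graph is therefore a path $y_0,y_1,\dots,y_k$, with $a_i\in\{0,1\}$ loops at $y_i$.

Lemma \ref{lem:count}(3) gives $1+|y_1y_2|+n_{y_2}\le3|y_1y_2|$, and $n_{y_2}\ge5$. Thus $y_1y_2=y_1+y_2+y_3$. Let $0<i<k$. The product $y_2y_i=(y_1^2-y_1-1)y_i$ has coefficient $1$ at $y_i$, and coefficient $a_i+a_{i\pm1}-1$ at $y_{i\pm1}$. Hence
$$0\le\ip{y_3y_i}{y_i}=\ip{(y_1y_2-y_1-y_2)y_i}{y_i}=a_{i-1}+2a_i+a_{i+1}-3,$$
which forces $a_i=1$.

As $2<d_c<3$, we can write $d_c=1+2\cos2\alpha$ with $0<\alpha<\pi/6$. Put $s_i=\sin((2i+1)\alpha)/\sin\alpha$. By induction $d(y_i)=s_i$ for $i\le k$. These numbers are positive, so $(2k+1)\alpha<\pi$. The dimension equation at $y_k$ reads $s_{k+1}=(a_k-1)s_k$. If $a_k=1$, then $(2k+3)\alpha=\pi$ and $d(y_k)=2\cos\alpha$. If $a_k=0$, then $(2k+2)\alpha=\pi$ and $d(y_k)=1$. Both cases contradict $d(y_k)\ge\delta>2$.
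\end{proof}

\begin{proposition}\label{prop:three}
If $n=3$, then $D$ is at most a computable absolute constant.
\end{proposition}

\begin{proof}
Write $X=1+c+c'$ with $\rho=d_{c'}/d_c\ge1$. If $\delta\ge2.78$, then $\rho\le4/\delta<1.44$ by Lemma \ref{lem:so3}. Otherwise $\rho\le\delta-1-1/\delta<1.44$. Theorem \ref{thm:squeeze} gives $1+\sqrt2\le\delta<3$, so
$$(\delta-1)\Delta(x)=\frac{(\rho-1)^2}{\rho(\delta+1)}<\frac{0.44^2}{1.44\cdot3.4}<0.04,\qquad T(x)<\frac34+0.2=0.95.$$
The same holds for $x^*$. Since $\Lambda(3,0.95)<0.87<8/9$, Theorems \ref{thm:gap} and \ref{thm:AB} apply.
\end{proof}

\subsection{At least four summands}\label{sub:four}

\begin{lemma}\label{lem:T}
If $n\ge4$, then
$$T(x),\,T(x^*)\le T_n:=\frac{n}{n+1}+\sqrt{\frac{(n-2)(n-1)^2}{(2n-1)(n^2+n-1)}}<\frac74.$$
\end{lemma}

\begin{proof}
Put $\sigma=\delta-m-1/\delta$, so that $\delta^2-1=(m+\sigma)\delta$. By Theorem \ref{thm:squeeze}, $0\le\sigma<1-1/n$. The $m$ numbers $d_c/\delta$, for $c\in S$, are at least $1$ and have sum $m+\sigma$. By convexity, the sum of their inverses is at most $m-1+1/(1+\sigma)$. Hence
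$$(\delta-1)\Delta(x)\le\frac{\delta-1}{\delta}\cdot\frac{(m-1)\sigma^2}{(1+\sigma)(m+\sigma)}=\frac{(n-2)\sigma^2}{(1+\sigma)(\delta+1)}\le\frac{(n-2)\sigma^2}{(1+\sigma)(n+\sigma)}.$$
The last expression increases with $\sigma$. At $\sigma=1-1/n$ it is the fraction under the square root in the statement, which is less than $1/2$. Finally $m/(\delta^2-1)>1/(n+1)$. The same argument applies to $x^*$.
\end{proof}

\begin{proposition}\label{prop:four}
If $n\ge4$, then $D$ is at most a computable constant depending only on $n$.
\end{proposition}

\begin{proof}
By Theorems \ref{thm:gap} and \ref{thm:AB}, it suffices to find $T\in[T_n,n-1)$ with $\Lambda(n,T)<4(n-1)/n^2$. For $n\le7$ use the following values:
$$\begin{array}{c|cccc}
n&4&5&6&7\\ \hline
T&1.17&1.3&1.4&1.4\\ \hline
\Lambda(n,T)&<0.72&<0.56&<0.46&<0.35\\ \hline
4(n-1)/n^2&3/4&16/25&5/9&24/49
\end{array}$$
For $n\ge8$ take $T=7/4$. Then
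$$\frac{n^2}{4(n-1)}\,\Lambda(n,T)=\frac7{16}\cdot\frac{n-1/4}{n-1}\cdot\frac{n}{n-7/4}\cdot\frac{n}{n-11/4}.$$
This decreases with $n$, and is less than $0.95$ at $n=8$.
\end{proof}

\subsection{Many summands}\label{sub:many}

\begin{proposition}\label{prop:many}
The number $n$ is at most a computable absolute constant.
\end{proposition}

\begin{proof}
Assume that $n$, and so $\delta$, is sufficiently large. All constants implied by $O(\cdot)$ are absolute and computable. By Lemma \ref{lem:T} and Theorem \ref{thm:gap},
\begin{equation}\label{eq:gap}
\|xu\|^2,\ \|x^*u\|^2\le\Lambda(n,7/4)\,\delta^2\|u\|^2=O(\delta)\|u\|^2\qquad(u\perp\dd).
\end{equation}
Steps 1--4 show that a product of two non-trivial basis elements misses, on average, at most $1+O(\delta^{-1/2})$ non-trivial basis elements. Step 5 shows that this is too few.

\medskip\noindent\emph{Step 1: $D=O(\delta^3)$.}
Put $\xi=x\otimes x\otimes x$, and let $\eta$ be the sum of the three vectors $X\otimes X\otimes1$, $X\otimes1\otimes X$ and $1\otimes X\otimes X$. Then
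$$[\xi,\xi]=\sum_{w\in xx^*}\frac1{d_w}\le1+\frac m\delta<2,\qquad[\eta,\xi]=\frac{3n^2}{\delta}>3n,$$
$$[\eta,\eta]=3n^2+6\sum_{w\in X}\frac{\ip{wX}{X}}{d_w}\le3n^2+6n+\frac6\delta\ip{X^2}{X}.$$
Theorem \ref{thm:schur} and Cauchy--Schwarz give $\ip{X^2}{X}\ge\delta n(n-4)/4$. On the other hand, the vector $X$ has squared norm $n$, and its component along $\dd$ has squared norm $\delta^4/D$. So \eqref{eq:gap} gives $\ip{X^2}{X}\le\delta^6/D+O(\delta^2)$. Therefore $D=O(\delta^3)$. Since $d_y\ge\delta$ for $y\ne1$, we also get $\Sigma=O(\delta^2)$ and $r=O(\delta)$.

\medskip\noindent\emph{Step 2: the number $\mu=D/\Sigma$ equals $\delta+O(\sqrt\delta)$.}
The projection of $\jj$ onto $\dd^\perp$ is $\jj-\dd/\mu$, and its norm is at most $\sqrt r$. By \eqref{eq:gap}, the vector
$$x^*(\jj-\dd/\mu)=\sum_y\big(|xy|-\delta d_y/\mu\big)\,y$$
has norm $O(\delta)$. Pairing it with $X$ gives
$$\sum_{c\in X}|xc|=\frac{\delta^3}{\mu}+O(\delta^{3/2}).$$
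By Lemma \ref{lem:count}, $\sum_yd_y(n-|xy|)=(n-\delta)\Sigma=O(\delta^2)$, and all terms of this sum are non-negative. Hence $\sum_{c\in X}(n-|xc|)=O(\delta)$. Thus $\delta^3/\mu=\delta^2+O(\delta^{3/2})$, as required.

\medskip\noindent\emph{Step 3: the eigenvalues of $W=\sum_yy^*y$ on $\dd^\perp$ are at most $\delta+O(\sqrt\delta)$.}
The operator $W$ is positive definite, and $W\dd=D\dd$. The element $W$ is central, because $\sum_yy^*\otimes ya=\sum_yay^*\otimes y$ for all $a\in B$, by Frobenius reciprocity.

Put $q=\Sigma^{-1}\sum_zd_z\,zz^*$. Its coefficients satisfy $0\le q_c=q_{c^*}\le1$. By Lemma \ref{lem:count},
$$\ip{q}{y^*y}=\frac1\Sigma\sum_zd_z|yz|=d_y\quad(y\in B),\qquad\text{hence}\qquad\|q\|^2=\frac1\Sigma\sum_zd_z^2=\mu.$$
In particular $\sum_{c\in X}(1-q_c^2)\le2\sum_{c\in X}(1-q_c)=2(n-\delta)<2$, and so $\sum_{c\notin X}q_c^2\le\mu-n+2$.

Let $u\perp\dd$ be a unit vector with $Wu=fu$. By \eqref{eq:gap} and Corollary \ref{cor:mean}, $\sum_{c\in X}\varphi_u(c)\le O(1)$. Therefore
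$$K:=\sum_cq_c^2(1+\varphi_u(c))\le\mu+\sum_{c\in X}\varphi_u(c)+2+(\mu-n+2)\le\delta+O(\sqrt\delta).$$
Apply Lemma \ref{lem:test} with $v_y=yu$. The sum on its left side is $\sum_y\|yu\|^2=f$. The last sum on its right side is
$$\sum_{w,y}\frac{\|wyu\|^2}{d_w}\le f+\frac1\delta\sum_y\ip{Wyu}{yu}=f+\frac{f^2}{\delta},$$
since $W$ is central. So $2f\le K(1+f/\delta)$, which gives $f\le\delta+O(\sqrt\delta)$.

\medskip\noindent\emph{Step 4: few fusion coefficients vanish.}
The component of $1$ along $\dd$ has squared norm $1/D$. So Step 3 gives $r=\ip{W1}{1}\le\delta+O(\sqrt\delta)$, while $r\ge n>\delta$. From $\Sigma^2\le rD$ we get $\Sigma\le r\mu$. With \eqref{eq:M}, this gives
\begin{equation}\label{eq:sizes}
r=\delta+O(\sqrt\delta),\qquad M=\delta+O(\sqrt\delta),\qquad\Sigma=\delta^2+O(\delta^{3/2}),\qquad D=\delta^3+O(\delta^{5/2}).
\end{equation}
The trace of $W$ is $\sum_{y,w}\|yw\|^2$. Expanding the square and using Step 3 again,
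$$\sum_{y,w,z}\Big(\ip{yw}{z}-\frac{d_yd_wd_z}{D}\Big)^2=\operatorname{trace}(W)-D\le\delta^2+O(\delta^{3/2}).$$
From now on, a \emph{pair} is an ordered pair $(y,z)$ of distinct elements of $B\setminus\{1\}$. For a pair, put
$$G_{y,z}=\{w\in B\setminus\{1\}:w\notin y^*z\}=\{w\in B\setminus\{1\}:z\notin yw\}.$$
Each $w\in G_{y,z}$ contributes at least $(\delta^3/D)^2=1-O(\delta^{-1/2})$ to the sum above. Hence
\begin{equation}\label{eq:zeros}
\sum_{(y,z)}|G_{y,z}|\le\delta^2+O(\delta^{3/2}).
\end{equation}

\medskip\noindent\emph{Step 5: the contradiction.}
Put $E_y=B\setminus yy^*$, a subset of $B\setminus\{1\}$. Let $(y,z)$ be a pair. Then $1\notin y^*z$, and $|y^*z|=r-|E_y\cup E_z|$ by Lemma \ref{lem:count}(1). Also $d_y^2=\Sigma-d(E_y)$ and $d_yd_z=\Sigma-1-d(G_{y,z})$. Therefore
\begin{align}
|E_y\cup E_z|&=1+|G_{y,z}|,\label{eq:card}\\
d(E_y)+d(E_z)+(d_y-d_z)^2&=2+2d(G_{y,z}).\label{eq:dim}
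\end{align}
By \eqref{eq:card}, the left side of \eqref{eq:dim} is at least $\delta>2$. So every pair has $|G_{y,z}|\ge1$ and $|E_y\cup E_z|\ge2$.

There are at least $\delta^2-O(\delta)$ pairs. By \eqref{eq:zeros}, all but $O(\delta^{3/2})$ of them have $|G_{y,z}|=1$. For these, the right side of \eqref{eq:dim} is at most $2+2M<3\delta$, so $|E_y|+|E_z|\le2$. At most one $y\ne1$ has $E_y=\emptyset$. Thus all but $O(\delta^{3/2})$ pairs satisfy
$$|G_{y,z}|=|E_y|=|E_z|=1.$$
Call these pairs \emph{good}.

Let $U=\{y\ne1:|E_y|=1\}$. The good pairs lie in $U\times U$, so $|B\setminus U|=O(\sqrt\delta)$ by \eqref{eq:sizes}. For $y\in U$ write $E_y=\{e(y)\}$. The map $e$ is injective, since $|E_y\cup E_z|\ge2$. So the set $U'=\{y\in U:e(y)\in U\}$ also omits only $O(\sqrt\delta)$ elements of $B$. Consequently $U'\times U'$ contains at least $\delta^2-O(\delta^{3/2})$ good pairs.

Put $\delta'=\sqrt{\Sigma-\delta}=\delta+O(\sqrt\delta)$. For $y\in U$ we have $d_y^2=\Sigma-d_{e(y)}=\delta'^2+O(\sqrt\delta)$, so
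\begin{equation}\label{eq:U}
d_y=\delta'+O(\delta^{-1/2})\qquad(y\in U).
\end{equation}
Let $(y,z)\in U'\times U'$ be a good pair, with $G_{y,z}=\{w\}$. By \eqref{eq:dim} and \eqref{eq:U},
$$d_w=\delta'-1+O(\delta^{-1/2}).$$
Comparing with \eqref{eq:U}, we see that $w\notin U$. Moreover $z$ belongs to $B\setminus yw$, and
$$d(B\setminus yw)=\Sigma-d_yd_w=\delta+\delta'+O(\sqrt\delta)<3\delta.$$
So, given $y$ and $w$, there are at most two choices for $z$. Hence $U'\times U'$ contains at most $2r|B\setminus U|=O(\delta^{3/2})$ good pairs. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:proof}

Let $\F$ be a simple unitary Grothendieck ring of multiplicity one. If $B$ has an invertible element other than $1$, then it has one of prime order $p$. By simplicity, $\F$ is then the Grothendieck ring of $\VVec(C_p)$.

Otherwise $\F$ is perfect and $n\ge2$. If $n=2$, apply Proposition \ref{prop:two}. If $n\ge3$, then $n$ is bounded by Proposition \ref{prop:many}, so $D$ is at most a computable constant $D_0$ by Propositions \ref{prop:three} and \ref{prop:four}.

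There are finitely many fusion rings of multiplicity one and rank at most $D_0$. By Ocneanu rigidity \cite{ENO}, each has finitely many complex categorifications up to equivalence. This proves the last assertion. \qed

\section{Observations and questions}\label{sec:obs}

Call a simple unitary fusion category of multiplicity one \emph{sporadic} if its fusion rules are in neither family of Theorem \ref{thm:main}. There are finitely many sporadic categories.

\subsection{Objects of small dimension}\label{sub:small}

\begin{corollary}\label{cor:small}
A non-trivial unitary fusion category of multiplicity one has a non-trivial simple object of dimension less than $2$, or else it has a sporadic subcategory. In particular, it has a non-trivial simple object of dimension at most an absolute constant.
\end{corollary}

\begin{proof}
A minimal non-trivial fusion subcategory is simple. The category $\PSU(2)_{2r-1}$ has a non-trivial simple object of dimension $2\cos(\pi/(2r+1))$.
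\end{proof}

Both this corollary and Theorem \ref{thm:main} fail in multiplicity two. The categories $\Rep(\mathrm{SL}(2,2^k))$, for $k\ge2$, are simple and of multiplicity two, and their smallest non-trivial dimension is $2^k-1$.

\begin{question}
Is there a sporadic category?
\end{question}

The constant $D_0$ given by the proof is far too large to settle this by enumeration.

\subsection{Integral fusion rings}

The number $\delta$ of Theorem \ref{thm:squeeze} is never an integer. This gives a statement with no exception and no categorification.

\begin{corollary}\label{cor:int}
A non-trivial integral fusion ring of multiplicity one has a non-trivial invertible basis element. If it is simple, it is the Grothendieck ring of $\VVec(C_p)$ for a prime $p$.
\end{corollary}

In particular, a non-trivial finite group $G$ with $\Rep(G)$ of multiplicity one is not perfect. In view of \cite{KC}, we ask:

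\begin{question}
Is every integral fusion category of multiplicity one solvable?
\end{question}

\subsection{Braided categories}

\begin{corollary}
Let $\mC$ be a unitary braided fusion category of multiplicity one without non-trivial invertible objects. Then $\mC$ is modular, and it is a Deligne product of simple modular categories. Each factor either has the fusion rules of $\PSU(2)_k$ with $k$ odd, or is sporadic.
\end{corollary}

\begin{proof}
Let $\mD$ be a fusion subcategory of $\mC$. Its M\"uger center is symmetric, hence integral \cite[\S9.9]{EGNO}, hence trivial by Corollary \ref{cor:int}. So $\mD$ is modular, and in particular so is $\mC$. By \cite[Theorem 4.2]{Mug}, a modular category is the Deligne product of any modular subcategory and its centralizer. By induction on the rank, $\mC$ is a product of simple categories. Apply Theorem \ref{thm:main} to each of them.
\end{proof}

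\subsection{Fusion rings without unitary categorification}\label{sub:rings}

Theorem \ref{thm:main} does not hold for abstract fusion rings. Let $A$ be an abelian group of order $2m+3$, with $m\ge2$. Take the self-dual basis consisting of $1$, $b$ and the elements $\rho_a=\rho_{-a}$ for $a\in A\setminus\{0\}$. Let $J$ be the sum of its non-trivial elements, put $\rho_0=b-1$, and define a commutative product by
$$\rho_a\rho_c=J-\rho_{a+c}-\rho_{a-c},\qquad b\rho_a=J-\rho_a,\qquad b^2=1+J\qquad(a,c\ne0).$$
All coefficients are $0$ or $1$. The following assignments are multiplicative:
\begin{itemize}
\item $\rho_a\mapsto-\psi(a)-\psi(-a)$ and $b\mapsto-1$, for $\psi$ a non-trivial character of $A$;
\item $\rho_a\mapsto d$ and $b\mapsto d+1$, for $d$ a root of $d^2=md+1$.
\end{itemize}
They give $m+3$ distinct characters, which are therefore linearly independent. So the product is associative, and we obtain a fusion ring of multiplicity one and rank $m+3$. It is simple: $\rho_a^2$ contains two distinct elements $\rho_c$, their product contains $b$, and $b^2$ contains every basis element.

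For $m=2$ this is ring no.~13 of rank $5$ in \cite{LPR}, and for $m=3$ we get rings no.~38 and 39 of rank $6$. No ring of this infinite family has a unitary categorification. Indeed, take non-trivial characters of $A$ with $\psi_1\psi_2\psi_3=1$, and let $\chi_1,\chi_2,\chi_3$ be the corresponding characters of the ring. The positive root $d$ is less than $m+1$, so
$$\sum_{w\in B}\frac{\chi_1(w)\chi_2(w)\chi_3(w)}{d_w}\le1-\frac{2m-1}{d}<0,$$
contrary to Theorem \ref{thm:schur}.

Unitarity enters our proof only through Theorem \ref{thm:schur} and Lemma \ref{lem:var}.

\begin{question}
Does Theorem \ref{thm:main} hold for all complex Grothendieck rings?
\end{question}

\end{document}
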